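\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Seq}{Seq}

\begin{document}

\title{A problem about $q$-difference and elliptic difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a linear difference equation of any order over a field of characteristic zero, where the operator is a dilation $x\mapsto qx$ of infinite order or a translation of infinite order on an elliptic curve. We prove that the Skolem--Mahler--Lech theorem holds for its solutions along all orbits of the operator, apart from an explicit finite set of orbits. It follows that every such equation has a Picard--Vessiot extension inside the ring of sequences. Along the remaining orbits, and over the algebraic numbers, we obtain a power saving for the number of zeros outside arithmetic progressions.
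\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $K$ is an algebraically closed field of characteristic zero and $\N=\{0,1,2,\dots\}$. The Skolem--Mahler--Lech theorem says that the zero set of a linear recurrence sequence over $K$ is the union of a finite set and finitely many arithmetic progressions. Much less is known when the coefficients of the recurrence vary. For coefficients that are polynomials in $n$, the question goes back to Rubel. Bell, Burris and Yeats \cite{BBY} answered it when the two extreme coefficients are constant. Wibmer \cite{Wib} related it to a basic question of difference Galois theory, namely whether the ring of sequences is large enough to contain Picard--Vessiot extensions.

Ghioca and Xie \cite[Section 1.4]{GX} state both questions for an arbitrary nonconstant rational function $g\in K(x)$ in place of $x+1$.

\begin{prob}[Skolem--Mahler--Lech]\label{pb:sml}
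Let $h_0,\dots,h_{d-1}\in K(x)$, let $\alpha$ be a point whose orbit under $g$ avoids their poles, and assume that
$$
u_{n+d}=\sum_{i=0}^{d-1}h_i(g^n(\alpha))\,u_{n+i}\qquad(n\in\N).
$$
Is $\{n\mid u_n=0\}$ the union of a finite set and finitely many arithmetic progressions?
\end{prob}

\begin{prob}[Picard--Vessiot]\label{pb:pv}
Does the associated linear difference equation over $K(x)$ have a Picard--Vessiot extension inside the ring of $K$-valued sequences?
\end{prob}

They solve Problem \ref{pb:sml} when $\deg g\geq2$. In degree one, their results concern intersections of orbits with curves, whereas $u_n=0$ is a hypersurface condition. A map of degree one and infinite order is conjugate to $x+1$ or to a dilation $qx$, and the second case is that of $q$-difference equations. When $q$ is an indeterminate one can expand in powers of $q$, as Garoufalidis \cite{Gar} does. For general $q$, the best result known to us is that of Bell, Ghioca and Tucker \cite{BGT15}: outside finitely many progressions, the zeros have Banach density zero. The situation is the same for difference equations on elliptic curves.

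\medskip

We treat these two cases together. Let $G$ be the multiplicative group $\Gm$ or an elliptic curve over $K$, and let $q\in G(K)$ be a point of infinite order. We write the group law additively, so that on $\Gm$ the point $\alpha+nq$ is the number $\alpha q^n$. Set $\kappa=1$ for $\Gm$ and $\kappa=2$ for an elliptic curve. The group $G[m]$ of $m$-torsion points is then isomorphic to $(\Z/m\Z)^\kappa$.

Given $A\in\GL_d(K(G))$ and $\alpha\in G(K)$, we consider the sequences
\begin{equation}\label{eq:system}
u_n=c\,v_n,\qquad v_{n+1}=A(\alpha+nq)\,v_n\qquad(n\in\N),
\end{equation}
where $c$ is a row vector and $v_0$ a column vector with entries in $K$. Companion matrices give the recurrences of Problem \ref{pb:sml}. Let $\Sigma\subset G(K)$ be the finite set of poles of $A$ and $A^{-1}$, and let $a_1,\dots,a_s$ represent its classes modulo $\Z q$. We define the \emph{resonance} of $\alpha$ by
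\begin{equation}\label{eq:rho}
\rho(\alpha):=\sum_{i=1}^s r_i^{-\kappa},\qquad r_i:=\text{the order of $a_i-\alpha$ in }G(K)/\Z q,
\end{equation}
where a term with $r_i=\infty$ is zero. It depends only on the orbit $\alpha+\Z q$. We call this orbit \emph{resonant} if $\rho(\alpha)\geq1$. An orbit that meets $\Sigma$ is resonant.

Our main result is the following.

\begin{thm}\label{thm:main}
At most $s^{2+2/\kappa}$ orbits are resonant. If the orbit of $\alpha$ is not resonant, there are positive integers $M$ and $B$ such that, for all $c$ and $v_0$, the zero set of the sequence \eqref{eq:system} consists of some full residue classes modulo $M$ in $\N$ and at most $B$ further integers.
\end{thm}

Some comments are in order.

\begin{itemize}
\item Nothing is assumed about the order, the slopes or the Galois group of the equation, or about the absolute values of $q$.

\item The theorem answers Problem \ref{pb:pv} positively for every dilation of infinite order, and also its analogue for elliptic curves. Here functions are viewed as sequences by evaluating them along any orbit that is not resonant. See Corollary \ref{cor:pv}.

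\item The theorem falls short of a full solution of Problem \ref{pb:sml} for dilations. Finitely many orbits are excluded, and they can be of interest: a coefficient $1-q^{n+1}$ at either end of a recurrence makes its orbit resonant. We prove nothing about $g(x)=x+1$.

\item Our method cannot reach every orbit that avoids $\Sigma$. See the end of Section \ref{sec:primes}.
\end{itemize}

For the excluded orbits, the uniformity in Theorem \ref{thm:main} lets us replace density zero by a power saving.

\begin{thm}\label{thm:all}
Let $K=\overline\Q$ and let $\alpha$ be any point such that $\alpha+nq\notin\Sigma$ for all $n\in\N$. Then the zero set of \eqref{eq:system} is the union of finitely many arithmetic progressions and a set with $O(N^{1/(\kappa+1)})$ elements up to $N$.
\end{thm}

Every orbit satisfies this hypothesis once finitely many terms are discarded.

\medskip

Section \ref{sec:dml} states a nonlinear form of Theorem \ref{thm:main} and deduces the result on Picard--Vessiot extensions. Section \ref{sec:sketch} outlines the proof, which occupies Sections \ref{sec:nf}--\ref{sec:proof}. Theorem \ref{thm:all} is proved in Section \ref{sec:all}.

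\section{Connection with arithmetic dynamics and Picard--Vessiot theory}\label{sec:dml}

The dynamical Mordell--Lang conjecture predicts that the times at which an orbit of a rational map visits a subvariety form a finite set together with finitely many arithmetic progressions. Bell, Ghioca and Tucker \cite{BGT10} proved it for \'etale endomorphisms. In the next result, the map may degenerate arbitrarily along finitely many fibres.

\begin{thm}\label{thm:dml}
Let $X$ be a smooth quasi-projective variety over $K$, let $\pi:X\to G$ be a morphism, and let $\Phi$ be a rational self-map of $X$ with $\pi\circ\Phi=\pi+q$. Let $\Sigma\subset G(K)$ be a finite set such that $\Phi$ is defined and \'etale on $X^\circ:=\pi^{-1}(G\setminus\Sigma)$, and define $\rho$ by \eqref{eq:rho}. If $x\in X(K)$ satisfies $\rho(\pi(x))<1$, then for every closed subvariety $V\subset X$ the set
$$
\{n\in\N\mid\Phi^n(x)\in V\}
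$$
is the union of a finite set and finitely many arithmetic progressions.
\end{thm}

Such a set $\Sigma$ exists whenever $\Phi$ is an isomorphism on generic fibres. This is the case for any birational map of a smooth projective surface that preserves a fibration and acts on the base by a dilation or an elliptic translation. The system \eqref{eq:system} corresponds to
\begin{equation}\label{eq:skew}
X=G\times\GL_d,\qquad\Phi(z,Y)=(z+q,A(z)Y),\qquad x=(\alpha,I).
\end{equation}
In this case we write $\Phi^n(x)=(\alpha+nq,Y_n)$, so that $u_n=cY_nv_0$.

\medskip

Let $\Seq_K$ be the ring of $K$-valued sequences, two sequences being identified when they agree from some point on. The shift $\sigma$ is an automorphism of this ring, and its ring of constants is $K$. The map $f\mapsto(f(\alpha+nq))_n$ embeds the difference field $K(G)$ in $\Seq_K$.

A \emph{Picard--Vessiot extension} for $\sigma Y=AY$ is a difference ring containing $K(G)$ that is a finite product of fields, has $K$ as its ring of constants, and is the total ring of fractions of $K(G)[Y,\det Y^{-1}]$ for some invertible solution matrix $Y$. It is called the total Picard--Vessiot ring in \cite[Chapter 1]{vdPS}. The passage from zero sets to such extensions is due to Wibmer \cite{Wib}.

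\begin{cor}\label{cor:pv}
Every system $\sigma Y=AY$ with $A\in\GL_d(K(G))$ has a Picard--Vessiot extension inside $\Seq_K$. The embedding of $K(G)$ may be taken along any orbit that is not resonant.
\end{cor}

\begin{proof}
The group $G(K)/\Z q$ is infinite, so some orbit $\alpha+\Z q$ is not resonant. Set $Y=(Y_n)_n$ and $S=K(G)[Y,\det Y^{-1}]\subset\Seq_K$. The ring $S$ is reduced and noetherian, and $\sigma$ restricts to an automorphism of $S$.

Let $f\in S$ be a non-zero-divisor. Up to a finite set, its zero set is the set of visits of the orbit \eqref{eq:skew} to a closed subvariety. If this set were infinite, Theorem \ref{thm:dml} would give a progression of zeros, of difference $m$ say. Then $f\,\sigma(f)\cdots\sigma^{m-1}(f)=0$, although each factor is a non-zero-divisor of $S$. Hence $f$ has finitely many zeros and is invertible in $\Seq_K$.

The total ring of fractions of $S$ therefore embeds in $\Seq_K$. It is a finite product of fields, and its constants are those of $\Seq_K$.
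\end{proof}

\section{Sketch of proof of Theorem \ref{thm:main}}\label{sec:sketch}

Skolem's method interpolates a sequence by $p$-adic analytic functions. It applies to \eqref{eq:system} provided that all the matrices $A(\alpha+nq)$ are invertible modulo $p$. Thus we need a prime modulo which none of the points $a_i-\alpha$ lies in the cyclic group generated by $q$.

\medskip

\noindent{\bf Step 1.} In Section \ref{sec:nf}, we reduce the search for this prime to number fields, by a specialization that preserves the orders $r_i$.

\medskip

\noindent{\bf Step 2.} In Section \ref{sec:primes}, we construct a homomorphism $\chi$, with values in the torsion of $G$, such that no $\chi(a_i-\alpha)$ is a multiple of $\chi(q)$. The points with $r_i=\infty$ are handled by two large auxiliary primes. For the others, a random choice fails at $a_i$ with probability at most $r_i^{-\kappa}$. Kummer theory realizes $\chi$ as the action of a Galois automorphism on division points. By Chebotarev's theorem, $\chi$ then factors through reduction modulo infinitely many primes.

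\medskip

\noindent{\bf Comment.} Kummer theory describes the relevant Galois group only up to a finite index, which depends on $\alpha$. We absorb this index by using division points of order much larger than the order of $\chi$. It therefore does not enter the condition $\rho(\alpha)<1$, and this is why only finitely many orbits are lost.

\medskip

\noindent{\bf Step 3.} In Section \ref{sec:padic}, we interpolate the orbit at the chosen prime.

\medskip

\noindent{\bf Conclusion.} On each residue class, all solutions are governed by one finite-dimensional space of $p$-adic analytic functions. Strassmann's theorem bounds their zeros uniformly.

\section{Reduction to number fields}\label{sec:nf}

Here is the arithmetic statement that we need.

\begin{prop}\label{prop:avoid}
Let $R$ be a finitely generated domain of characteristic zero that is smooth over $\Z$, and let $\cG$ be $\Gm$ or an elliptic curve over $R$. Let $q,x_1,\dots,x_s\in\cG(R)$, with $q$ of infinite order, and let $r_i$ be the order of $x_i$ modulo $\Z q$. Assume that $\sum_i r_i^{-\kappa}<1$.

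Then there are an odd prime $p$, a finite unramified extension of $\Q_p$ with ring of integers $O$, and an injective homomorphism $R\to O$ such that no $x_i$ becomes a multiple of $q$ in $\cG(O/pO)$.
\end{prop}

In this section we deduce it from Theorem \ref{thm:primes} below. We use N\'eron's specialization theorem (see \cite[Section 11.1]{SerMW}), and recall its proof in order to cover both groups.

\begin{lem}\label{lem:neron}
There is a homomorphism from $R$ to a number field $F$ such that $\cG(R)\to\cG(F)$ is injective.
\end{lem}

\begin{proof}
The group $\cG(R)$ is finitely generated, by the unit theorem for finitely generated rings and the Mordell--Weil--N\'eron theorem (see \cite[Chapters 2 and 6]{Lang}). Hence one connected finite \'etale Galois cover of $\Spec(R\otimes\Q)$ splits all the covers $[2]^{-1}(x)$ with $x\in\cG(R)$. By Hilbert's irreducibility theorem, some closed point of $\Spec(R\otimes\Q)$ has the whole Galois group as its decomposition group. Let $F$ be its residue field and let $H$ be the kernel of $\cG(R)\to\cG(F)$.

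Let $x\in H$. The fibre of $[2]^{-1}(x)$ at our closed point contains the $F$-rational point $0$. This point is fixed by the whole Galois group, so it extends to a section $y$ over $R\otimes\Q$. Since $[2]$ is finite and $R$ is normal, $y\in\cG(R)$. Then $y\in H$ and $x=2y$. Thus $H=2H$.

Specialization in characteristic zero is injective on torsion, so $H$ is torsion-free. Being finitely generated, it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avoid}]
The specialization of Lemma \ref{lem:neron} preserves the orders $r_i$ and keeps $q$ of infinite order. Apply Theorem \ref{thm:primes} over $F$, and choose one of the resulting primes $\fp$, of odd residue characteristic $p$, at which the image of $R$ is integral. Its inverse image in $R$ is a maximal ideal $\mathfrak m$, and no $x_i$ is a multiple of $q$ in $\cG(R/\mathfrak m)$.

Let $O$ be the ring of Witt vectors of the finite field $R/\mathfrak m$. By smoothness, the completion of $R$ at $\mathfrak m$ is isomorphic to $O[[t_1,\dots,t_k]]$ for some $k\geq0$, and $R$ embeds in it. The zero set of a nonzero power series is closed and nowhere dense in $(pO)^k$. As $R$ is countable, Baire's theorem gives a point of $(pO)^k$ at which no nonzero element of $R$ vanishes. Evaluation at that point is the required homomorphism.
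\end{proof}

\section{Existence of primes that avoid the singularities}\label{sec:primes}

\begin{thm}\label{thm:primes}
Let $G$ be $\Gm$ or an elliptic curve over a number field $F$. Let $q,x_1,\dots,x_s\in G(F)$, with $q$ of infinite order, and let $r_i$ be the order of $x_i$ modulo $\Z q$. Assume that $\sum_i r_i^{-\kappa}<1$. Then some finite extension of $F$ has infinitely many primes $\fp$ modulo which no $x_i$ is a multiple of $q$.
\end{thm}

For $s=1$ this is a theorem of Schinzel \cite{Sch} on $\Gm$ and of Kowalski \cite{Kow} on elliptic curves. We need all $s$ conditions to hold at the same prime. For this we combine a union bound in a Kummer group with Chebotarev's theorem, a device used by Adamczewski and Bell \cite{AB} for the singularities of Mahler equations. For maps of degree at least two, primes at which an orbit avoids given points are constructed in \cite{BGHKST}; see also \cite{Zha}.

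\subsection{Galois action on division points}

Set $\cE=\End(G_{\overline F})$. This ring is $\Z$ or an imaginary quadratic order. Enlarging $F$, we assume that all its elements are defined over $F$. Let $T=\varprojlim G[n]$. We use two classical theorems.

\begin{itemize}
\item[(A)] The image of $\Gal(\overline F/F)$ in $\operatorname{Aut}(T)$ contains an open subgroup of the group of scalars $\widehat\Z^\times$. For $\Gm$ this is cyclotomic theory. For elliptic curves, with or without complex multiplication, see \cite{Ser72}.

\item[(B)] Let $P_1,\dots,P_t\in G(F)$ be linearly independent over $\cE$, and choose compatible systems $(P_{j,n})_n$ with $nP_{j,n}=P_j$. For $\gamma\in\Gal(\overline F/F)$, set $\tau_j(\gamma)=(\gamma P_{j,n}-P_{j,n})_n\in T$. Then $(\tau_1,\dots,\tau_t)$ maps the subgroup acting trivially on $T$ onto an open subgroup of $T^t$. See \cite{Rib} and \cite[Theorem 1]{Ber}.
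\end{itemize}

\begin{lem}\label{lem:kummer}
In the situation of {\rm(B)}, there is an integer $e\geq1$ with the following property. For every multiple $N$ of $e$ and all $z_1,\dots,z_t\in G[N/e]$, some $\gamma\in\Gal(\overline F/F)$ acts on $G[N^2]$ as multiplication by $1+N$ and satisfies $\gamma P_{j,N}-P_{j,N}=z_j$ for all $j$.
\end{lem}

\begin{proof}
The automorphisms that act on $T$ by scalars form a closed subgroup of $\Gal(\overline F/F)$. The maps $\tau_j$ and the scalar define a continuous homomorphism from this subgroup to $T^t\rtimes\widehat\Z^\times$. Its image is closed, and has finite index by (A) and (B). The image is thus open. So for some $e$ it contains every pair $(\tau,u)$ with $\tau\in eT^t$ and $u\equiv1\pmod e$.

The image of $eT$ in $G[N]$ is $G[N/e]$. It remains to choose $\tau$ lifting $(z_1,\dots,z_t)$ and a unit $u\equiv1+N\pmod{N^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:primes}}

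Extend $Q_1=q$ to a maximal $\cE$-independent subfamily $Q_1,\dots,Q_t$ of $q,x_1,\dots,x_s$. There are $m\geq1$ and $\lambda_{ij}\in\cE$ such that $mx_i=\sum_j\lambda_{ij}Q_j$ for all $i$. Choose points $P_j$ with $mP_j=Q_j$. They are $\cE$-independent, and
\begin{equation}\label{eq:decomp}
q=mP_1,\qquad x_i=\theta_i+\sum_{j=1}^t\lambda_{ij}P_j,\qquad\theta_i\in G[m].
\end{equation}
We enlarge $F$ so that the module $\Lambda:=G[m]+\sum_j\cE P_j$ lies in $G(F)$.

Fix distinct primes $\ell$ and $\ell'$ that do not divide $m$ and are large enough for the conditions below. We are going to choose $z\in G[m]$, $w\in G[\ell]$ and $z_2,\dots,z_t\in G[\ell']$ such that none of the elements
\begin{equation}\label{eq:xi}
\xi_i:=(\theta_i+\lambda_{i1}z)+\lambda_{i1}w+\sum_{j\geq2}\lambda_{ij}z_j\ \in\ G[m]\oplus G[\ell]\oplus G[\ell']
\end{equation}
belongs to $\Z w$. There are three kinds of indices $i$, and each is handled in its own component.

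\medskip

\noindent\emph{Indices with $\lambda_{ij}\neq0$ for some $j\geq2$.} We take $\ell'>s$ and prime to the degrees of all nonzero $\lambda_{ij}$. If $z_2,\dots,z_t$ are chosen uniformly and independently, the last component of $\xi_i$ vanishes with probability $(\ell')^{-\kappa}$. Some choice therefore makes it nonzero for all these indices.

\medskip

\noindent\emph{Remaining indices with $\lambda_{i1}\notin\Z$.} If there are none, take $w=0$. Otherwise write $\cE=\Z+\Z\omega$ and $\lambda_{i1}=b_i+b_i'\omega$ with $b_i'\neq0$. We take $\ell$ prime to all the $b_i'$. The endomorphism $\omega$ does not act on $G[\ell]$ as an integer $b$, since $\omega-b$ would then be divisible by $\ell$ in $\cE$. Hence there is $w\in G[\ell]$ with $\omega w\notin\Z w$. It follows that $\lambda_{i1}w\notin\Z w$ for all these indices.

\medskip

\noindent\emph{Remaining indices with $\lambda_{i1}\in\Z$.} Set $m_i=m/\gcd(m,\lambda_{i1})$. If $z$ is uniformly distributed in $G[m]$, then $\lambda_{i1}z$ is uniformly distributed in $G[m_i]$. The event $\theta_i+\lambda_{i1}z=0$ is thus impossible unless $\theta_i\in G[m_i]$, in which case it has probability $m_i^{-\kappa}$. In that case \eqref{eq:decomp} gives
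$$
m_ix_i=m_i\lambda_{i1}P_1\in\Z q,
$$
so that $r_i\leq m_i$. The probability is therefore always at most $r_i^{-\kappa}$. Since $\sum_i r_i^{-\kappa}<1$, some $z$ makes the first component of $\xi_i$ nonzero for all these indices.

\medskip

With these choices made, set $z_1=z+w$ and $N=em\ell\ell'$, and let $\gamma$ be given by Lemma \ref{lem:kummer}. For $x\in\Lambda$, define
$$
\chi(x)=\gamma y-y,\qquad\text{where }Ny=x.
$$
As $\gamma$ is trivial on $G[N]$, this does not depend on $y$, and $\chi:\Lambda\to G[N]$ is $\cE$-linear. We have $\chi(P_j)=z_j$. For $x\in G[m]$ we have $y\in G[N^2]$, and so $\chi(x)=Ny=x$. By \eqref{eq:decomp} and \eqref{eq:xi},
\begin{equation}\label{eq:chi}
\chi(q)=mw,\qquad\chi(x_i)=\xi_i\notin\Z w.
\end{equation}

Let $L$ be the field generated over $F$ by all $N$-division points of $\Lambda$. It is a finite Galois extension of $F$. Chebotarev's theorem gives infinitely many primes $\fp$ of $F$, unramified in $L$, such that $\gamma|_L$ is the Frobenius element of a prime $\mathfrak P$ above $\fp$. We discard those that divide $N$ and those of bad reduction. Reduction modulo $\mathfrak P$ is then bijective on $N$-torsion.

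Suppose that $x\in\Lambda$ reduces to zero, and let $Ny=x$. Then $y$ has the same reduction as a point of $G[N]$, and this reduction is fixed by Frobenius. Hence $\chi(x)$ reduces to zero, and so $\chi(x)=0$. If $x_i\equiv nq\pmod\fp$ for some $n\in\Z$, we would thus get $\chi(x_i)=n\chi(q)$, contrary to \eqref{eq:chi}. \qed

\medskip

The weaker assumption that no $x_i$ lies in $\Z q$ would not suffice. On $\Gm$, take the three numbers $-1$, $\sqrt q$ and $-\sqrt q$. The quotient of the multiplicative group of a residue field by the powers of $q$ is cyclic, so it has at most one element of order two. One of the three numbers is therefore a power of $q$ modulo every prime at which $q$ is a unit.

\section{$p$-adic interpolation of the orbit}\label{sec:padic}

Given Proposition \ref{prop:avoid}, the argument of this section is that of \cite{BGT10}. We include it because our map is not defined everywhere. For a $p$-adic ring or field $O$, we write $O\langle z\rangle$ for the ring of power series in $z=(z_1,\dots,z_k)$ whose coefficients tend to zero. We use the following case of a theorem of Poonen \cite{Poo}, which refines a lemma of Bell \cite{Bell}.

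\begin{thm}[Bell, Poonen]\label{thm:poonen}
Let $O$ be the ring of integers of a finite extension of $\Q_p$, with $p$ odd. If $\psi\in O\langle z\rangle^k$ satisfies $\psi(z)\equiv z\pmod p$, then there is $\Psi\in O\langle z,t\rangle^k$ such that $\Psi(z,n)=\psi^n(z)$ for all $n\in\N$.
\end{thm}

\begin{prop}\label{prop:arcs}
Keep the assumptions of Theorem \ref{thm:dml}, and let $K_0\subset K$ be a finitely generated field over which $G,q,X,\pi,\Phi,x$ and the points of $\Sigma$ are defined. Then there are an embedding of $K_0$ in a finite extension $E$ of some $\Q_p$, and integers $n_0\geq0$ and $M\geq1$, with the following property.

For each $j\geq n_0$, the points $\Phi^{j+Mt}(x)$, $t\in\N$, lie in one affine open subset of $X_E$. For every regular function $f$ on this subset, the map $t\mapsto f(\Phi^{j+Mt}(x))$ is given by an element of $E\langle t\rangle$.

If $\Phi$ is an open immersion on $X^\circ$, one can take $n_0=0$.
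\end{prop}

\begin{proof}
Set $\alpha=\pi(x)$. We spread out the data over a finitely generated ring $R$, smooth over $\Z$, with fraction field $K_0$. We obtain a group scheme $\cG$ as in Proposition \ref{prop:avoid}, a smooth $R$-scheme $\cX$ of finite type, and a morphism $\pi:\cX\to\cG$. The points $q$, $x$ and $a\in\Sigma$ become sections. Let $\mathcal U\subset\cG$ be the complement of the sections in $\Sigma$, and set $\cX^\circ=\pi^{-1}(\mathcal U)$. After localizing $R$, the map $\Phi$ extends to an \'etale morphism $\cX^\circ\to\cX$ with $\pi\circ\Phi=\pi+q$. We may take it to be an open immersion if it is one over $K$.

Apply Proposition \ref{prop:avoid} to the points $a_i-\alpha$, and extend scalars to the resulting ring $O$. Let $E$ be its fraction field. No point $\alpha+nq$ is congruent modulo $p$ to a point of $\Sigma$, so all these points lie in $\mathcal U(O)$. By induction, $\Phi^n(x)\in\cX^\circ(O)$ for every $n\in\N$.

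The set $\cX^\circ(O/pO)$ is finite. The reduced orbit is thus periodic from some index $n_0$ on, with some period $N$. If $\Phi$ is an open immersion, it is injective on this set, and we can take $n_0=0$.

Let $\bar y$ be a point of the cycle. The completed local ring of $\cX$ at $\bar y$ is $O[[z_1,\dots,z_k]]$, and the $O$-points reducing to $\bar y$ correspond to $(pO)^k$. In these coordinates $\Phi^N$ is given by some $\varphi\in O[[z]]^k$ with $\varphi(0)\in(pO)^k$. Its linear part is invertible modulo $p$, because $\Phi$ is \'etale along the cycle. Hence
$$
\psi(z):=p^{-1}\varphi(pz)\in O\langle z\rangle^k
$$
reduces modulo $p$ to an invertible affine map over a finite field. Some iterate $\psi^b$ is then congruent to the identity, and we can use the same $b$ for all points of the cycle.

Set $M=Nb$. Let $f$ be a regular function on the generic fibre of an affine neighbourhood of $\bar y$ in $\cX$. After multiplication by a power of $p$, it expands in $O[[z]]$. Thus $f(pz)\in E\langle z\rangle$. Theorem \ref{thm:poonen}, applied to $\psi^b$, now gives the result.
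\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:dml}}\label{sec:proof}

We recall Strassmann's theorem. Let $O$ be the ring of integers of $E$. If $f\in O\langle t\rangle$ has a nonzero reduction $\bar f$ modulo the maximal ideal, then $f$ has at most $\deg\bar f$ zeros in $O$. In particular, a nonzero element of $E\langle t\rangle$ has finitely many zeros in $\N$.

\begin{proof}[Proof of Theorem \ref{thm:dml}]
Apply Proposition \ref{prop:arcs} with a field $K_0$ over which $V$ is also defined. For $n_0\leq j<n_0+M$, the condition $\Phi^{j+Mt}(x)\in V$ amounts to the vanishing at $t$ of finitely many elements of $E\langle t\rangle$. It therefore holds either for all $t\in\N$ or for finitely many.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\rho(\alpha)\geq1$, then $r_i\leq s^{1/\kappa}$ for some $i$. The group $G(K)/\Z q$ has exactly $r^{\kappa+1}$ elements killed by $r$. The number of resonant orbits is thus at most
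$$
s\sum_{r\leq s^{1/\kappa}}r^{\kappa+1}\leq s^{2+2/\kappa}.
$$

Now assume that $\rho(\alpha)<1$, and apply Proposition \ref{prop:arcs} to \eqref{eq:skew}. Here $\Phi$ is an open immersion on $X^\circ$, so $n_0=0$. Fix $j$ with $0\leq j<M$. As functions of $t$, the entries of $Y_{j+Mt}$ span a finite-dimensional subspace $W_j$ of $E\langle t\rangle$. The $O$-module $W_j\cap O\langle t\rangle$ is the unit ball of a norm on $W_j$, so it is finitely generated. The reductions of its elements are therefore polynomials of degree at most some integer $B_j$. By scaling and Strassmann's theorem, every nonzero element of $W_j$ has at most $B_j$ zeros in $\N$.

Let $c$ and $v_0$ be arbitrary vectors over $K$. We can write
$$
cYv_0=\sum_\nu e_\nu L_\nu(Y),
$$
where the $e_\nu\in K$ are linearly independent over $K_0$ and the $L_\nu$ are linear forms over $K_0$ in the entries of $Y$. Since $Y_n$ has entries in $K_0$, we have $u_n=0$ if and only if $L_\nu(Y_n)=0$ for all $\nu$. Each function $t\mapsto L_\nu(Y_{j+Mt})$ belongs to $W_j$. If all of them are zero, then $u$ vanishes on $j+M\N$. Otherwise $u$ has at most $B_j$ zeros in this class. Any positive integer $B\geq\sum_jB_j$ has the required property.
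\end{proof}

\section{Zeros along resonant orbits}\label{sec:all}

In this section $K=\overline\Q$. We apply Theorem \ref{thm:main} at the generic point of $G$, which is never resonant, and then use heights to pass to the points $\alpha+nq$.

We may assume that $c\neq0$. For $k\in\N$, define the row vector
$$
w_k(x)=c\,A(x+(k-1)q)\cdots A(x+q)A(x)\in K(G)^d,
$$
with $w_0=c$. Set $\alpha_n=\alpha+nq$. Under the assumption of Theorem \ref{thm:all}, every $w_k$ is regular at every $\alpha_n$ with $n\in\N$, and
\begin{equation}\label{eq:shift}
u_{n+k}=w_k(\alpha_n)\,v_n.
\end{equation}

\begin{lem}\label{lem:span}
There are positive integers $M$ and $B$ such that, for any $B+1$ distinct indices $k\in M\N$, the vectors $w_k$ span the same $K(G)$-vector space as the whole family $(w_k)_{k\in M\N}$.
\end{lem}

\begin{proof}
Let $\Omega$ be an uncountable algebraically closed field containing $K(G)$, and let $\eta\in G(\Omega)$ be the generic point of $G$. No nonzero multiple of $\eta$ lies in $G(K)$, so $\rho(\eta)=0$. Let $M$ and $B$ be given by Theorem \ref{thm:main} over $\Omega$, for the point $\eta$.

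Let $W\subset\Omega^d$ be the span of $B+1$ vectors as in the statement. As $\Omega$ is uncountable, there is a column vector $v$ annihilated by $W$ and by none of the countably many $w_k$ outside $W$. The sequence $(w_kv)_k$ has more than $B$ zeros in $M\N$, so it vanishes on $M\N$. Hence $w_k\in W$ for all $k\in M\N$. Linear dependence over $\Omega$ descends to $K(G)$.
\end{proof}

Let $X$ denote the usual coordinate on $\Gm$, or the first coordinate in a Weierstrass equation $Y^2=f(X)$. Let $h(x)$ be the absolute logarithmic Weil height of $X(x)$. As $n\to\infty$, both $h(nq)$ and $h(\alpha_n)$ have exact order of magnitude $n^\kappa$.

\begin{lem}\label{lem:height}
Let $H\geq1$, and let $D$ be a nonzero minor of a matrix whose rows are among $w_0,\dots,w_H$. Then every zero $x$ of $D$ on the affine part of $G$ satisfies $h(x)=O(H^{\kappa+1})$. The implied constant depends only on $G$, $q$, $A$ and $c$.
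\end{lem}

\begin{proof}
Express $A(x+y)$ as a quotient of polynomials in the affine coordinates of $x$ and $y$. For all but finitely many $j$, we can substitute $y=jq$ without making the denominator vanish identically on $G$. Treating the other $j$ one by one, we get
$$
A(x+jq)=N_j(x)/\delta_j(x)\qquad(j\in\N).
$$
Here $\delta_j$ and the entries of $N_j$ are polynomials of bounded degree in the coordinates of $x$, and $\delta_j$ is nonzero on $G$. Their coefficients lie in a fixed number field and have height $O((j+1)^\kappa)$.

Let $b\leq d$ be the size of the minor, and set $\widetilde D=D\prod_{j<H}\delta_j^{\,b}$. Then $\widetilde D$ is a sum of $e^{O(H)}$ products. Each product has, for each $j<H$, at most $d$ factors among $\delta_j$ and the entries of $N_j$, together with a bounded number of entries of $c$. The Gauss norm at finite places and the $\ell^1$-norm at infinite places are submultiplicative. Summing over all places, we find that $\widetilde D$ is a polynomial of degree $O(H)$ and of height
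$$
O\Big(H+\sum_{j<H}(j+1)^\kappa\Big)=O(H^{\kappa+1}).
$$
On an elliptic curve, we replace $\widetilde D$ by $\widetilde D(X,Y)\widetilde D(X,-Y)$ and substitute $f(X)$ for $Y^2$. This preserves both estimates.

In either case, $X(x)$ is a root of a nonzero polynomial in one variable of height $O(H^{\kappa+1})$. By Cauchy's bound at each place, the height of a root exceeds that of the polynomial by at most $\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $M$ and $B$ from Lemma \ref{lem:span}, and let $b\geq1$ be the rank of the family $(w_k)_{k\in M\N}$. A residue class modulo $M$ on which $u$ is eventually zero contributes one progression and a finite set. Consider any other class, and suppose that it contains zeros
$$
n+k_0<n+k_1<\cdots<n+k_B,\qquad k_0=0,\quad k_B=H.
$$
By Lemma \ref{lem:span}, the rows $w_{k_0},\dots,w_{k_B}$ have a nonzero minor $D$ of size $b$.

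We claim that $D(\alpha_n)=0$. All minors of size $b+1$ of the family $(w_k)_{k\in M\N}$ vanish identically. If $D(\alpha_n)\neq0$, every $w_k(\alpha_n)$ with $k\in M\N$ would thus be a linear combination of the $w_{k_i}(\alpha_n)$. By \eqref{eq:shift}, $u$ would vanish on $n+M\N$, which we have excluded.

For large $n$, Lemma \ref{lem:height} now gives $n^\kappa=O(H^{\kappa+1})$. Hence $H\geq\varepsilon n^{\kappa/(\kappa+1)}$ for some fixed $\varepsilon>0$. It follows that our class contains $O(N^{1/(\kappa+1)})$ zeros in $[N,2N]$. Summing over dyadic intervals and over the classes modulo $M$ proves the theorem.
\end{proof}

\end{document}
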